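# Global regularity and relaxation for the gyroaveraged Fokker-Planck-Landau equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the finite Larmor radius approximation of the Fokker-Planck-Landau equation across a uniform magnetic field, coupled to the Poisson equation. For a class of cross sections containing the screened Coulomb one, every smooth nonnegative datum, of any size and possibly with vacuum, generates a unique global smooth solution. This solution converges to a Maxwellian faster than any power of time. We deduce that the Vlasov-Poisson-Landau system itself has global smooth solutions for large, nearly gyrotropic data when the magnetic field is strong enough. The approximation then holds uniformly for all times.

## 1 Introduction

In a magnetically confined plasma, a particle turns many times around a field line before collisions deflect it appreciably. Gyrokinetic theory removes this rotation by averaging and describes a gas of Larmor circles. We show that the resulting collisional equation develops no singularity, and that it passes this property on to the original kinetic equation.

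The magnetic field is uniform and directed along $e_3$, and the particle density does not depend on $x_3$. The position $x$ lies in $\mathbb T^2=\mathbb R^2/L\mathbb Z^2$, where $L>0$ is arbitrary, and the velocity is $v=(\bar v,v_3)\in\mathbb R^3$. Put $J\bar v=(v_2,-v_1)$. In the finite Larmor radius scaling the density solves
$$\partial_tf^\varepsilon+\frac1\varepsilon\mathcal Tf^\varepsilon+E[f^\varepsilon]\cdot\nabla_vf^\varepsilon=Q(f^\varepsilon,f^\varepsilon),\qquad \mathcal T=\bar v\cdot\nabla_x+J\bar v\cdot\nabla_{\bar v}.\tag{1.1}$$
Here $E[f]=-\nabla\phi$ and $-\Delta\phi=q(\rho-\bar\rho)$, where $\rho=\int f\,dv$, $\bar\rho$ is the mean of $\rho$, and $q\ge0$ is a constant. The collision operator is
$$Q(f,h)=\operatorname{div}_v\int a(v-v')\big[f(v')\nabla h(v)-h(v)\nabla f(v')\big]dv',\qquad a(u)=\sigma(|u|)\Big(I-\frac{u\otimes u}{|u|^2}\Big).$$
We assume throughout that $\sigma\in C^1(0,\infty)$ satisfies
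$$\sigma>0,\qquad \sigma(s)+s|\sigma'(s)|\le C\min(1,s^2),\qquad \liminf_{s\to\infty}s\,\sigma(s)>0.\tag{H}$$
The main example is the screened Coulomb interaction. Rutherford's law, integrated over impact parameters up to the Debye length, gives the momentum transfer rate
$$\sigma(s)=\frac{\sigma_0}{s}\ln\Big(1+\frac{s^4}{s_0^4}\Big),\qquad \sigma_0,s_0>0,\tag{1.2}$$
as in Chandrasekhar's computation [10]. The kernel $1/s$ is obtained from (1.2) by replacing the logarithm with a constant.

The flow of $\mathcal T$ is $2\pi$-periodic, and $\langle\cdot\rangle$ denotes the average along it. We call $g$ *gyrotropic* if $\mathcal Tg=0$. This means that $g$ depends only on the center $y=x+J\bar v$ of the Larmor circle, on its radius $r=|\bar v|$, and on $v_3$. The formal limit of (1.1) as $\varepsilon\to0$ is
$$\partial_tg+J\langle E[g]\rangle\cdot\nabla_xg=\langle Q(g,g)\rangle,\qquad\mathcal Tg=0.\tag{1.3}$$

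The collisionless limit was studied in [12, 5]. Bostan and Caldini [7] computed $\langle Q(g,g)\rangle$, found that it diffuses in position as well as in velocity, and derived its conservation laws. Equation (1.3) is their model for densities independent of $x_3$. Its equilibria and fluid limits are described in [6, 8], and general geometries are treated formally in [9]. For a linear Fokker-Planck operator and a quasineutral closure, Hauray and Nouri [18] obtained global weak solutions and short time uniqueness in the same geometry. We know of no global regularity theorem for (1.3).

For the Landau equation, global smooth solutions are known near Maxwellians [16, 17], near vacuum [21], and in the homogeneous case [15]. For large inhomogeneous data there are renormalized solutions [25] and continuation criteria [19], and very hard potentials can produce singularities [4]. The closest large data theorems concern two other models. In the fuzzy Landau equation [14], collisions are spread in space by a smooth, everywhere positive kernel, which supplies ellipticity. In the Landau-Fermi-Dirac equation [13], the Pauli principle supplies an upper bound. Equation (1.3) has neither feature: two circles interact only if they meet, and their interaction kernel is unbounded.

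Let $w=(1+|v|^2)^{1/2}$. Let $\|h\|_{n,k}$ be the norm of the space $\{w^kh\in H^n(\mathbb T^2\times\mathbb R^3)\}$, and let $\mathcal S$ be the intersection of these spaces. Maxwellians are always independent of $x$.

**Theorem 1.1.** *Let $g^{\rm in}\in\mathcal S$ be nonnegative, gyrotropic and not identically zero. Then (1.3) has a unique nonnegative solution $g\in C^1([0,\infty);\mathcal S)$ with $g(0)=g^{\rm in}$. It is positive for $t>0$. If $M$ is the Maxwellian with the mass, momentum and kinetic energy of $g^{\rm in}$, then for all $n,k,l$*
$$\|g(t)-M\|_{n,k}\le C_{n,k,l}(1+t)^{-l}.$$

**Theorem 1.2.** *Let $g^{\rm in}$ and $g$ be as above. There are $\varepsilon_0>0$ and a neighborhood $\mathcal U$ of $g^{\rm in}$ in $\mathcal S$ with the following properties.*

1. *For $\varepsilon\le\varepsilon_0$ and every nonnegative $f^{\rm in}\in\mathcal U$, (1.1) has a unique nonnegative solution $f^\varepsilon\in C^1([0,\infty);\mathcal S)$ with $f^\varepsilon(0)=f^{\rm in}$.*
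2. *For every $l$ we have $\|f^\varepsilon(t)-M^\varepsilon(t)\|_{6,9}=O(t^{-l})$, where $M^\varepsilon(t)$ is the Maxwellian with the mass, momentum and total energy of $f^\varepsilon(t)$.*
3. *If $\varepsilon\to0$ and $f^{\rm in}\to g^{\rm in}$ in $\mathcal S$, then $\sup_{t\ge0}\|f^\varepsilon(t)-g(t)\|_{n,k}\to0$ for all $n,k$.*

Theorem 1.2 is a kinetic counterpart of the regularity theorem for rapidly rotating fluids in [2]. The datum $g^{\rm in}$ need not be close to equilibrium, to vacuum or to a homogeneous state. We do not treat the unscreened kernel $\sigma=1/s$, densities depending on $x_3$, or data far from being gyrotropic.

The proof rests on two facts. First, the Sobolev embedding of $H^1$ into $L^\infty_xL^2_v$, false in general, holds for gyrotropic functions. Second, a set of small measure cannot contain most of the circles that meet a given circle of unit size. Starting from the conservation of mass, these facts give a lower bound for $g$ before any upper bound is known. The upper bounds follow from it.

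Section 2 contains the local theory, and Section 3 the two facts just mentioned. Vacuum is excluded in Section 4 and upper bounds are proved in Section 5. Theorem 1.1 is proved in Section 6 and Theorem 1.2 in Section 7. The Sobolev estimates are postponed to the appendices.

## 2 Average operator and local theory

The symbol $\iint$ denotes integration over $\mathbb T^2\times\mathbb R^3$. We write $\rho_j=\int w^jf\,dv$, $m_j=\iint w^jf$ and $|\xi|_A^2=A\xi\cdot\xi$. Constants $c,C>0$ may always depend on $\sigma,L,q$ and on the indices of the norms.

With $A=A[f]=a*_vf$, $b=\operatorname{div}_vA$ and $\Gamma=-\operatorname{div}_vb$, we have
$$Q(f,h)=\operatorname{div}_v(A\nabla_vh-bh)=A:\nabla_v^2h+\Gamma h .$$
The kernels of $b$ and $\Gamma$ are $-2\sigma u/|u|^2$ and $2(s\sigma)'/s^2$, where $s=|u|$. By (H) they are bounded by $C/w(u)$ and $C/w(u)^2$. Since $w(v)\le2w(v')w(v-v')$, for $f\ge0$ we get
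$$|A|\le C\rho,\qquad|b|\le C\rho_iw^{-i}\ \ (i=0,1),\qquad|\Gamma|\le C\rho_jw^{-j}\ \ (j=0,1,2).\tag{2.1}$$

In the coordinates $(y,v)$, the flow of $\mathcal T$ is the rotation $\Phi_\alpha(y,\bar v,v_3)=(y,e^{\alpha J}\bar v,v_3)$. The gradient $D$ and the derivative $\partial_r$ refer to these coordinates, whereas $\nabla_x$ and $\nabla_v$ refer to $(x,v)$. Thus
$$\nabla_x=D_y,\qquad\nabla_v=(D_{\bar v}-JD_y,\ \partial_{v_3}).$$
We choose the norms $\|h\|_{n,k}^2=\sum_{j\le n}\iint w^{2k}|D^jh|^2$. For the corresponding scalar products, $\mathcal T$ is antisymmetric and $\langle\cdot\rangle$ is an orthogonal projection.

For $\xi\in\mathbb R^5$ put $\xi_\alpha=(e^{\alpha J}\xi_{\bar v}-J\xi_y,\xi_3)$. If $\varphi$ is gyrotropic, then $(\nabla_v\varphi)\circ\Phi_\alpha=(D\varphi)_\alpha$. We have $|\xi_\alpha|^2=|\xi|^2-2|\xi_{\bar v}||\xi_y|\cos(\alpha-\alpha_0)$ for some $\alpha_0$. Hence, for measurable $I\subset[0,2\pi]$ of positive measure,
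$$\int_I|\xi_\alpha|^2d\alpha\ge c(|I|)\,|\xi|^2,\qquad c(|I|)>0.\tag{2.2}$$

Set $N(f,h)=Q(f,h)-E[f]\cdot\nabla_vh$. Since $\langle E\cdot\bar v\rangle=-\langle\mathcal T\phi\rangle=0$, equation (1.3) reads $\partial_tg=\langle N(g,g)\rangle=\mathcal L_gg$, where
$$\mathcal L_gh=\frac1{2\pi}\int_0^{2\pi}N(g,h\circ\Phi_{-\alpha})\circ\Phi_\alpha\,d\alpha .$$
This is a second order differential operator commuting with the flow. Its principal part is given by the quadratic form
$$\xi\mapsto\frac1{2\pi}\int_0^{2\pi}|\xi_\alpha|^2_{A[g]\circ\Phi_\alpha}\,d\alpha.\tag{2.3}$$

The next three statements are proved in Appendix A.

**Lemma 2.1.** *Let $f,h\in\mathcal S$, $n\ge6$ and $k\ge2$. Let $\partial$ be a product of at most $n$ constant vector fields of bounded length. Then*
$$\Big|\iint w^{2k}\Big(\partial N(f,h)\,\partial h+|\nabla_v\partial h|^2_{A[f]}\Big)\Big|\le C\big(\|f\|_{6,2}\|h\|_{n,k}+\|f\|_{n,2}\|h\|_{n-1,k}\big)\|h\|_{n,k}.$$
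*Moreover, $\|N(h,f)\|_{j,k}\le C\|h\|_{j,2}\|f\|_{j+4,k}$ for every $j\ge0$.*

**Proposition 2.1.** *For nonnegative data in $\mathcal S$, gyrotropic in the case of (1.3), equations (1.1) and (1.3) have unique maximal nonnegative solutions in $C^1([0,T^*);\mathcal S)$. If $T^*<\infty$, the norm $\|\cdot\|_{6,2}$ of the solution is unbounded.*

**Proposition 2.2.** *Let $g$ solve (1.3) on $[0,T]$. If $\varepsilon\to0$ and $0\le f^{\rm in}\to g(0)$ in $\mathcal S$, then $f^\varepsilon$ is eventually defined on $[0,T]$ and tends to $g$ in $C([0,T];\mathcal S)$.*

For $F=F(v)\ge0$, let $\xi=\nabla\ln F$ on $\{F>0\}$ and define
$$\mathcal D_v(F)=\frac12\int\!\!\int F(v)F(v')\,|\xi(v)-\xi(v')|^2_{a(v-v')}\,dv\,dv',\qquad\mathcal D(f)=\int\mathcal D_v(f(x,\cdot))\,dx.$$
For $0\le F\in\mathcal S$, the function $\sqrt F$ is Lipschitz and $|\nabla F|^2/F$ decays rapidly. Computations with $\ln F$ are therefore justified by using $\ln(F+\delta)$ and letting $\delta\to0$.

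**Proposition 2.3.** *Let $g$ solve (1.3), and let $\omega=\omega(r,v_3)$ be a smooth function of $v$. Then*
$$\frac d{dt}\iint\omega\beta(g)+\iint\omega\beta''(g)|\nabla_vg|_A^2=\iint\beta(g)\big(A:\nabla^2\omega+2b\cdot\nabla\omega\big)+\iint\omega\Gamma\big(g\beta'(g)-\beta(g)\big).\tag{2.4}$$
*Mass, momentum and kinetic energy are conserved, and $\frac d{dt}\iint g\ln g=-\mathcal D(g)$.*

*Solutions $f$ of (1.1) satisfy the same entropy identity. They conserve the mass, $\iint v_3f$, and the total energy*
$$\frac12\iint|v|^2f+\frac\varepsilon2W,\qquad W=\int\rho\phi\,dx\ge0 .$$
*Finally, $\varepsilon\frac d{dt}\iint\bar vf=J\iint\bar vf$.*

**Proof.** The test function $\omega\beta'(g)$ is gyrotropic, so the average can be removed from $\langle N(g,g)\rangle$. The electric term is a multiple of $\iint\beta(g)\,r^{-1}\partial_r\omega\;\mathcal T\phi$, which vanishes. Next,
$$\beta'(g)Q(g,g)=A:\nabla_v^2\beta(g)-\beta''(g)|\nabla_vg|_A^2+\Gamma g\beta'(g),$$
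and two integrations by parts give (2.4). The other assertions follow from the usual properties of $Q$, from $\iint\bar vg=0$ and $\int\rho E\,dx=0$, and from the continuity equation $\varepsilon\partial_t\rho+\operatorname{div}_x\int\bar vf\,dv=0$. ∎

If $\omega\ge0$ and $\beta$ is convex and piecewise smooth, regularization gives (2.4) with $\le$ in place of $=$.

## 3 Gyrotropic functions

We use the solid tori $\Omega_j=\{v:(r-2)^2+v_3^2<4^{-j}\}$ and the sets $\Sigma_j=\mathbb T^2\times\Omega_j$, for $0\le j\le3$. They are invariant under the flow, and $1<r<3$ on them.

**Lemma 3.1.** *For gyrotropic $F\ge0$ and $\varphi$, and for $l\in\mathbb R$,*
$$\sup_x\int_{r\ge1}F\,dv\le C\iint_{r\ge1}\big(F+|\nabla_xF|\big),\tag{3.1}$$
$$\sup_x\int w^l\varphi^2\,dv\le C\iint w^l\big(\varphi^2+|\nabla_x\varphi|^2+\mathbf 1_{r\le1}|\partial_r\varphi|^2\big).\tag{3.2}$$

**Proof.** Regard $F$ as a function of $(y,r,v_3)$. Integrating in the angle of $\bar v$ at fixed $x$ averages $F$ over the circle $|y-x|=r$.

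For $r\ge1$, the integral of $F$ over this circle is at most $C$ times the integral of $F+|D_yF|$ over the annulus $r<|y-x|<r+1$. The annulus meets $O(r)$ periodic cells. This proves (3.1), and hence the part $r\ge1$ of (3.2).

For $r\le1$, put $z=y-x$ and apply the divergence theorem to $z\varphi^2$. The mean of $\varphi^2$ over $|z|=r$ is at most
$$C\int_{|z|<r}\Big(\frac{\varphi^2}{r^2}+|D_y\varphi|^2\Big)dz\le C\int_{|z|<1}\Big(\frac{\varphi^2}{|z|^2+|\bar v|^2}+|D_y\varphi|^2\Big)dz .$$
Integrate over $|\bar v|<1$ and use Hardy's inequality in $\{|z|<1,\ |\bar v|<1\}\subset\mathbb R^4$. On this set $w$ is comparable to a function of $v_3$ alone, so integration in $v_3$ gives (3.2). ∎

The next lemma is classical; compare [19].

**Lemma 3.2.** *If $S\subset B_R$ and $|S|\ge\mu>0$, then for all $v,\xi\in\mathbb R^3$*
$$\int_S|\xi|^2_{a(v-v')}\,dv'\ge c(\mu,R)\,w^{-3}\big(|\xi|^2+|v\times\xi|^2\big).$$

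**Proof.** Take $|\xi|=1$. The integrand equals $\sigma(s)s^{-2}d^2$, where $s=|v-v'|$ and $d$ is the distance from $v'$ to the line $v+\mathbb R\xi$. On at least half of $S$ we have $d\ge c$. There $c\le s\le Cw$, so $\sigma(s)s^{-2}\ge cw^{-3}$ by (H). Finally, $d\ge|v\times\xi|-R$. ∎

**Proposition 3.1.** *Suppose that $g\ge0$, and that $g\ge\kappa>0$ on $\Sigma_3$. Put $\mathcal E_l(\varphi)=\iint w^l|\nabla_v\varphi|^2_{A[g]}$. Then $A[g]\ge cw^{-3}I$, and for gyrotropic $\varphi$*
$$\iint w^{l-3}|D\varphi|^2\le C\mathcal E_l(\varphi),\qquad\sup_x\int w^{l-1}\varphi^2dv\le C\mathcal E_l(\varphi)+C\iint w^{l-1}\varphi^2.\tag{3.3}$$
*The constants depend on $\kappa$.*

**Proof.** Along a circle, $\nabla_v\varphi$ is the sum of the constant vector $(-JD_y\varphi,0)$ and the rotating vector $(\partial_r\varphi\,\bar v/r,\partial_{v_3}\varphi)$. The cross terms have zero average, and we find
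$$\big\langle|\nabla_v\varphi|^2+|v\times\nabla_v\varphi|^2\big\rangle=|D\varphi|^2+\Big(\frac{r^2}2+v_3^2\Big)|\nabla_x\varphi|^2+(v_3\partial_r\varphi-r\partial_{v_3}\varphi)^2 .$$
The right side dominates $|D\varphi|^2$ and $cw^2(|\nabla_x\varphi|^2+\mathbf 1_{r\le1}|\partial_r\varphi|^2)$. Apply Lemma 3.2 and (3.2). ∎

On $\Sigma_1$, a lower bound in measure already gives ellipticity at every point.

**Proposition 3.2.** *There is $\eta_1\in(0,|\Sigma_2|/2)$, depending only on $L$, with the following property. If $g\ge0$ is gyrotropic and $|\{g<\delta\}\cap\Sigma_1|\le\eta_1$, then for every gyrotropic $\varphi$*
$$\big\langle|\nabla_v\varphi|^2_{A[g]}\big\rangle\ge c\,\delta\,|D\varphi|^2\quad\text{on }\Sigma_1 .$$

**Proof.** The set $\mathcal N=\{g<\delta\}\cap\Sigma_1$ is invariant under the flow. Let $n(x)=\int\mathbf 1_{\mathcal N}(x,v)\,dv$. Writing $\mathbf 1_{\mathcal N}$ as a function of center, radius and $v_3$, we have
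$$\langle n\rangle(y,r)=\frac1{4\pi^2}\int_{\Omega_1}\int_0^{2\pi}\!\!\int_0^{2\pi}\mathbf 1_{\mathcal N}\big(y+re^{i\alpha}+r'e^{i\alpha'},r',v_3'\big)\,d\alpha\,d\alpha'\,dv' .$$
Let $1<r,r'<3$. The map $(\alpha,\alpha')\mapsto re^{i\alpha}+r'e^{i\alpha'}\in\mathbb T^2$ has Jacobian $rr'|\sin(\alpha-\alpha')|$, and it has bounded multiplicity away from its critical set. Separating the region $|\sin(\alpha-\alpha')|<\lambda$ gives $\langle n\rangle\le C(\lambda+|\mathcal N|/\lambda)$. Hence $\langle n\rangle\le C|\mathcal N|^{1/2}$ on $\Sigma_1$.

Choose $\eta_1$ so that this is at most $|\Omega_1|/4$. Then $n\le|\Omega_1|/2$ on at least half of each orbit in $\Sigma_1$. At such points $A[g]\ge c\delta I$ by Lemma 3.2, and (2.2) concludes the proof. ∎

**Remark 3.1.** The change of variables above is the one that produces the kernel $\chi$ of [7]. It degenerates as $r\to0$, which is why the sets $\Omega_j$ avoid the axis.

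## 4 Absence of vacuum

In Sections 4 to 6, $g$ is the maximal solution of (1.3) with datum $g^{\rm in}$. By Proposition 2.3, the quantities $m_2$ and $\iint g\ln_+g$ are bounded on $[0,T^*)$, and $\int_0^{T^*}\mathcal D(g)\,dt<\infty$.

**Proposition 4.1.** *We have $g(t)>0$ for $0<t<T^*$.*

**Proof.** There is a disc $O$ on which $\rho>0$ at all times close to $t$. By Lemma 3.2, $A[g]$ is positive definite on $O\times\mathbb R^3$ at these times. By (2.2) and (2.3), $\mathcal L_g$ is locally uniformly elliptic there. The strong maximum principle gives $g(t)>0$ on $O\times\mathbb R^3$.

Every point $x$ lies on a Larmor circle that meets $O$. Hence $\rho(t)>0$ everywhere, and the argument applies with $O=\mathbb T^2$. ∎

The following estimate is the main step. No upper bound on $g$ or $\rho$ enters its constants.

**Proposition 4.2.** *There are $\eta_0,\tau_0>0$, depending on $g$ only through its mass, with the following property. Suppose that*
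$$|\{g(t_0)<\delta\}\cap\Sigma_0|\le\eta_0,\qquad 0<\tau<\tau_0 .$$
*Then $g(t)\ge\kappa$ on $\Sigma_3$ for all $t\in[t_0+\tau,t_0+\tau_0]$ with $t<T^*$. Here $\kappa>0$ depends only on $\delta$, $\tau$ and the mass.*

**Proof.** All cutoffs below are smooth functions of $(r,v_3)$ with values in $[0,1]$.

*Step 1: ellipticity.* Use (2.4) with $\beta=(1-g/\delta)_+$ and a cutoff $\omega$ supported in $\Omega_0$ and equal to $1$ on $\Omega_1$. Since $|\beta|\le1$ and $|g\beta'-\beta|\le1$, (2.1) gives $\frac d{dt}\iint\omega\beta\le C_0$, where $C_0$ depends only on the mass. For $t_0\le t\le t_0+\tau_0$ it follows that
$$|\{g(t)<\delta/2\}\cap\Sigma_1|\le2\eta_0+2C_0\tau_0 .$$
Choose $\eta_0$ and $\tau_0$ so that the right side is at most $\eta_1$. Proposition 3.2 then applies on this whole interval. From now on, constants may depend on $\delta$.

*Step 2: a logarithmic estimate.* Following Moser [22], take $\Lambda\ge1$ and put
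$$\delta'=e^{-\Lambda}\,\frac\delta2,\qquad z=1+\ln_+\frac{\delta/2}{g+\delta'} .$$
Then $1\le z\le1+\Lambda$. As a function of $g$, $z$ is convex, with $z''\ge(z')^2$ and $|gz'|\le1$. Use (2.4) with $\beta=z$ and a cutoff $\omega$ supported in $\Omega_1$ and equal to $1$ on $\Omega_2$. We obtain
$$\frac d{dt}\iint\omega z+c\iint\omega|Dz|^2\le C\Lambda .$$
At each time, $z=1$ on at least half of $\Sigma_2$. Poincaré's inequality therefore gives
$$\int_{t_0}^t\iint_{\Sigma_2}z^2\le C\Lambda.\tag{4.1}$$

*Step 3: iteration.* Let $p\ge2$ and $\varphi=z^{p/2}$. Let $\zeta$ be a cutoff supported in $\Omega_2$, and put $Z=1+\|\zeta\|_{C^2}$. Apply (2.4) with $\beta=z^p$ and $\omega=\zeta^4$. Since $|g\beta'-\beta|\le(p+1)z^p$,
$$\frac d{dt}\iint\zeta^4\varphi^2+c\iint\zeta^4|D\varphi|^2\le CpZ^2\iint\rho\,\zeta^2\varphi^2 .$$
The density $\rho$ is only known to be integrable. But (3.1) gives
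$$\iint\rho\,\zeta^2\varphi^2\le\|\rho\|_{L^1}\sup_x\int\zeta^2\varphi^2dv\le C\iint\zeta^2\big(\varphi^2+\varphi|\nabla_x\varphi|\big).$$
By Young's inequality,
$$\frac d{dt}\iint\zeta^4\varphi^2+c\iint|D(\zeta^2\varphi)|^2\le Cp^2Z^4\iint_{\{\zeta>0\}}\varphi^2 .$$
This is the standard Caccioppoli inequality for parabolic subsolutions. Moser's iteration [22], over nested solid tori between $\Omega_2$ and $\Omega_3$, turns it into
$$\sup_{\Sigma_3}z(t)^2\le C_\tau\int_{t-\tau}^t\iint_{\Sigma_2}z^2 .$$
By (4.1), $z(t)\le C_\tau\sqrt\Lambda$ on $\Sigma_3$, with $C_\tau$ independent of $\Lambda$. Choose $\Lambda$ so large that this is at most $\Lambda$. Then $g+\delta'\ge e\delta'$, so $g\ge\delta'$ on $\Sigma_3$. ∎

To make the lower bound uniform for large times, we use the entropy dissipation. The first inequality below is a variant of Desvillettes' estimate [11].

**Lemma 4.1.** *Let $F\ge0$ be a Schwartz function of $v$ with $\int F\le K$, where $K\ge1$. Suppose that $F\ge\mu>0$ on a set $S\subset B_R$ with $|S|\ge\mu$. Then there is a field $\ell(v)=p+\lambda v$, with $p\in\mathbb R^3$ and $\lambda\in\mathbb R$, such that*
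$$\int Fw^{-3}|\nabla\ln F-\ell|^2dv\le C(\mu,R)\,K\,\mathcal D_v(F).\tag{4.2}$$
*Moreover, there are $\delta,C>0$, depending only on $\mu,R,K$, such that*
$$|\{F<\delta\}\cap B_R|\le C\mathcal D_v(F).\tag{4.3}$$

**Proof.** Let $\xi=\nabla\ln F$ and $e(v,v')=|\xi(v)-\xi(v')|^2_{a(v-v')}$. Subtracting a field $p+\lambda v$ from $\xi$ does not change $e$.

Call a triple $(z_1,z_2,z_3)\in S^3$ good if no line passes within distance $c$ of all three points. For small $c=c(\mu,R)$, the good triples have measure at least $\mu^3/2$. Averaging over them, we find one for which
$$\sum_{i<j}e(z_i,z_j)+\sum_i\int F(v)\,e(v,z_i)\,dv\le C\mathcal D_v(F).$$
As in Lemma 3.2, $\sum_ia(v-z_i)\ge cw^{-3}I$. Hence, for any $\ell$ and $\tilde\xi=\xi-\ell$,
$$cw^{-3}|\tilde\xi(v)|^2\le\sum_ie(v,z_i)+\sum_i|\tilde\xi(z_i)|^2_{a(v-z_i)}.\tag{4.4}$$
Choose $\ell$ so that $\tilde\xi(z_1)=0$ and $\tilde\xi(z_2)\perp z_2-z_1$. Then $|\tilde\xi(z_2)|^2\le Ce(z_1,z_2)$. Since $a(0)=0$, (4.4) at $v=z_3$ gives $|\tilde\xi(z_3)|^2\le C\mathcal D_v(F)$. Integrating (4.4) against $F$ proves (4.2).

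For (4.3) we may assume that $\mathcal D_v(F)$ is small. Since $F\ge\mu$ on $S$,
$$c(|p|+|\lambda|)^2\le\int Fw^{-3}|\ell|^2=-\int F\operatorname{div}(w^{-3}\ell)-\int Fw^{-3}\ell\cdot\tilde\xi\le C(|p|+|\lambda|).$$
Thus $p$ and $\lambda$ are bounded. The function $G=\sqrt F\,e^{-p\cdot v/2-\lambda|v|^2/4}$ then satisfies $\|\nabla G\|^2_{L^2(B_R)}\le C\mathcal D_v(F)$, and $G\ge c$ on $S$. By Poincaré's inequality its mean on $B_R$ is at least $c/2$. Chebyshev's inequality gives (4.3). ∎

**Proposition 4.3.** *There are $t_1\in(0,T^*)$ and $\kappa>0$ such that $g\ge\kappa$ on $[t_1,T^*)\times\Sigma_3$.*

**Proof.** If $T^*<\infty$, take $t_0>0$ with $T^*-\tau_0<t_0<T^*$, and apply Propositions 4.1 and 4.2.

Suppose now that $T^*=\infty$, and let $d>0$. For all large $t$ there is $t_0\in[t-\tau_0,t-\tau_0/2]$ with $\mathcal D(g(t_0))\le d$. By Proposition 4.2, it suffices to find $d,\delta>0$ such that, at any time,
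$$\mathcal D(g)\le d\quad\Longrightarrow\quad|\{g<\delta\}\cap\Sigma_0|\le\eta_0 .$$

The bounds on mass, energy and entropy provide fixed $\mu,R,K$ and a set $X\subset\mathbb T^2$, with $|X|\ge c$, such that Lemma 4.1 applies to $g(x,\cdot)$ for $x\in X$. We may take $R\ge4+2L$. By (4.3), for some fixed $\delta_1>0$,
$$|\{g<\delta_1\}\cap(X\times B_R)|\le Cd .$$
The half turn $(x,\bar v,v_3)\mapsto(x+2J\bar v,-\bar v,v_3)$ preserves both $g$ and Lebesgue measure. For every $x$, the set $\{v\in B_R:x+2J\bar v\in X\}$ has measure at least $c$. Consequently
$$|\{v\in B_R:g(x,v)\ge\delta_1\}|\ge c/2$$
for all $x$ outside a set of measure $Cd$.

Discard also the set $\{\rho>K'\}$, whose measure is at most $C/K'$, and apply (4.3) again. For some $\delta=\delta(K')>0$ we get
$$|\{g<\delta\}\cap\Sigma_0|\le C/K'+C(K')\,d .$$
Choose $K'$ large, and then $d$ small. ∎

## 5 Upper bounds

Constants may now depend on $t_1$, $\kappa$ and $g(t_1)$, but not on $t\in[t_1,T^*)$.

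**Proposition 5.1.** *For $k\ge-8$,*
$$\|w^kg(t)\|_\infty\le C_k\Big(1+\sup_{t_1\le s\le t}m_{k+8}(s)\Big).$$
*In particular $g\le Cw^8$.*

**Proof.** Let $\nu(K)=\sup_t\int(\rho_1-K)_+dx$. We split $\rho_1$ into the contributions of $\{|v|>R\}$, of $\{|v|\le R,\ g>K_0\}$, and of the remaining velocities. The first two have integral at most $C/R+CR/\ln K_0$, and the third is bounded by $CR^4K_0$. Hence $\nu(K)\to0$ as $K\to\infty$.

Let $p=2^j$ with $j\ge1$, let $l$ lie in a bounded set, and put $\varphi=(w^lg)^{p/2}$. Use (2.4) with $\beta=g^p$ and $\omega=w^{lp}$. By (2.1) and (3.3),
$$\frac d{dt}\|\varphi\|_2^2+\mathcal E_0(\varphi)\le Cp^2\iint\rho_1w^{-1}\varphi^2\le Cp^2\Big[K\|\varphi\|_2^2+\nu(K)\big(\mathcal E_0(\varphi)+\|\varphi\|_2^2\big)\Big].$$
Choose $K=K_p\ge1$ so that $Cp^2\nu(K_p)\le1/2$.

Nash's inequality on the unit cubes of the five-dimensional phase space, combined with (3.3), gives
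$$\|\varphi\|_2^2\le\lambda\mathcal E_0(\varphi)+C\lambda^{-5/2}\|w^4\varphi\|_1^2,\qquad0<\lambda\le1 .$$
Taking $\lambda=c/(p^2K_p)$, we obtain
$$\frac d{dt}\|w^lg\|_p^p+\|w^lg\|_p^p\le C(p^2K_p)^{7/2}\,\|w^{l+8/p}g\|_{p/2}^p.\tag{5.1}$$

The case $p=2$, $l=-4$ shows that $\|w^{-4}g\|_2\le C$. Since $\rho_1\le CR^{13/2}\|w^{-4}g\|_{L^2_v}+\rho_2/R$, it follows that $\nu(K)\le C(R^{13}/K+1/R)$ for all $R\ge1$. Thus $\nu(K)\le CK^{-1/14}$, and we may take $K_p=Cp^{28}$.

We now iterate as in [1]. Let $l_j=k+2^{3-j}$ and $X_j=\sup_{[t_1,t]}\|w^{l_j}g\|_{2^j}$. By (5.1),
$$X_j\le\max\big\{C,\ (C2^{105j})^{2^{-j}}X_{j-1}\big\}.$$
The product of these factors converges, and $X_0=\sup m_{k+8}$. Let $j\to\infty$. ∎

**Lemma 5.1.** *Let $0\le f\in\mathcal S$ with $f\ge\kappa$ on $\Sigma_3$, and let $k\ge4$. Then*
$$\iint w^kQ(f,f)\le Cm_0-c\,m_{k-3}+C\iint\rho_2w^{k-4}f .$$

**Proof.** This is a Povzner inequality. Integrating by parts and symmetrizing gives
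$$\int w^kQ(f,f)\,dv=k\int\!\!\int ff'\,\frac{\sigma(s)}{s^2}\,\Pi\,dv\,dv',$$
where $s=|v-v'|$ and
$$\Pi=-(w^2-w'^2)(w^{k-2}-w'^{k-2})+\frac{k-2}2\,(w^{k-4}+w'^{k-4})\,|v\times v'|^2 .$$
By symmetry we may assume $w'\le w$. For a large constant $C_k$, we have $\Pi\le-w^k/4$ when $w'\le w/C_k$. When $w'>w/C_k$, the bound $|v\times v'|\le s|v|$ gives
$$\sigma s^{-2}\Pi\le Cw^{k-2}\le Cw^{k-4}w'^2 .$$
In the first region we keep only $v'\in\Omega_3$ and large $|v|$. There $\sigma s^{-2}\ge cw^{-3}$. ∎

The last term in Lemma 5.1 is not controlled by moments. We absorb it with a weighted entropy dissipation.

**Proposition 5.2.** *For every $k$, we have $m_k(t)+\|w^kg(t)\|_\infty\le C_k(1+t)$.*

**Proof.** Let $k\ge6$ and $\mathcal F=m_k+\iint w^{k-2}g\ln g$. Since $g\le Cw^8$,
$$g|\ln g|\le C\sqrt w\,g+Ce^{-\sqrt w/2} .$$
In particular $\mathcal F\ge m_k/2-C$. Combine Lemma 5.1 with (2.4) for $\beta=g\ln g$ and $\omega=w^{k-2}$. By (2.1) and the energy bound,
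$$\mathcal F'+c\,m_{k-3}+4\mathcal E_{k-2}(\sqrt g)\le C+C\iint\rho_2w^{k-7/2}g\le C+C\sup_x\int w^{k-7/2}g\,dv .$$
We use $g\le Cw^8$ for $|v|\le R$ and (3.3) for $|v|>R$. This gives
$$\sup_x\int w^{k-7/2}g\,dv\le C_R+CR^{-1/2}\big(\mathcal E_{k-2}(\sqrt g)+m_{k-3}\big).$$
For large $R$ we obtain $\mathcal F'\le C$. The pointwise bound follows from Proposition 5.1. ∎

The next result is proved in Appendix B.

**Proposition 5.3.** *If $\|w^kg\|_\infty$ is bounded on $[t_1,T^*)$ for every $k$, then $g$ is bounded in $\mathcal S$ on $[0,T^*)$.*

**Corollary 5.1.** *The solution is global: $T^*=\infty$.*

**Proof.** Otherwise Propositions 5.2 and 5.3 would contradict Proposition 2.1. ∎

## 6 Convergence to equilibrium

The two propositions of this section serve for both (1.3) and (1.1). Write $\Omega=\Omega_3$ and $\Sigma=\Sigma_3$. For multi-indices $|\mu|\le3$, choose functions $\chi_\mu\in C_c^\infty(\Omega)$ dual to the monomials $v^\mu$. For a function $\psi$ on $\Sigma$ put $\psi_\mu=\int\psi\chi_\mu\,dv$, and define
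$$P\psi=\psi_0+p\cdot v+\lambda|v|^2,\qquad p_j=\psi_{e_j},\quad\lambda=\psi_{2e_3}.$$
Thus $P$ projects onto the collision invariants. Let $\psi^\perp=\psi-P\psi$. Let $\Psi$ be the mean of $P\psi$ in $x$, and let $O=\|P\psi-\Psi\|_{L^2(\Sigma)}$.

Below, $M$ is a centered Maxwellian of temperature $\Theta$. Constants are uniform when its mass and temperature range over a compact subset of $(0,\infty)^2$.

**Proposition 6.1.** *Let $0\le f\in\mathcal S$ have the mass and momentum of $M$. Suppose that $\kappa\le f\le1/\kappa$ on $\Sigma$, and that $f\le Kw^{-9}$ with $K\ge1$. Put*
$$\psi=\ln\frac fM,\qquad u=\sqrt f-\sqrt M,\qquad U^2=\iint w^{-3}u^2,\qquad H=\iint f\ln\frac fM,\qquad d=\Big|\iint|v|^2(f-M)\Big| .$$
*Then, for $j>2$ and $\theta=5/(j+3)$,*
$$\|\psi^\perp\|^2_{L^2(\Sigma)}\le CK\mathcal D(f),\qquad U^2\le CK^4\big(\mathcal D(f)+O^2+d^2\big),\tag{6.1}$$
$$\|u\|_2^2\le H\le CK\iint w^2u^2\le C_jK\,U^{2-2\theta}(1+m_j)^\theta.\tag{6.2}$$

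**Proof.** Let $\xi=\nabla_v\psi$. For each $x$, (4.2) provides a field $\ell$ with
$$\int fw^{-3}|\xi-\ell|^2dv\le CK\mathcal D_v(f(x,\cdot)).$$
By Poincaré's inequality on $\Omega$, $\psi$ lies within distance $(CK\mathcal D_v)^{1/2}$ in $L^2(\Omega)$ of a collision invariant whose gradient is $\ell$. This proves the first inequality of (6.1). It also bounds the coefficients of $\ell-\nabla_vP\psi$ by $(CK\mathcal D_v)^{1/2}$.

Write $\Psi=\gamma+p_0\cdot v+\lambda_0|v|^2$, $\ell_0=\nabla\Psi$ and $\Delta=\mathcal D(f)+O^2+d^2$. The preceding estimates give
$$\iint fw^{-3}|\xi-\ell_0|^2\le CK^2\Delta .$$
Since $f$ and $M$ have the same mass and momentum,
$$\iint f\,\xi\cdot\ell_0=\iint(f-M)\Big(\frac{v\cdot\ell_0}\Theta-6\lambda_0\Big)=\frac{2\lambda_0}\Theta\iint|v|^2(f-M).$$
Using $\iint fw^5\le CK$, we deduce
$$c(|p_0|+|\lambda_0|)^2\le\iint f|\ell_0|^2\le C(|p_0|+|\lambda_0|)\,K^{3/2}\Delta^{1/2} .$$
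Therefore
$$\iint fw^{-3}|\xi|^2+\|\psi-\gamma\|^2_{L^2(\Sigma)}\le CK^3\Delta .$$

The measure $Mw^{-3}dv$ is a bounded perturbation of a uniformly log-concave measure, so it satisfies a Poincaré inequality [3]. In particular, for any constant $s$,
$$\int Mw^{-3}|G-s|^2dv\le C\int Mw^{-3}|\nabla G|^2dv+C\int_\Omega|G-s|^2dv .$$
Take $G=\sqrt{f/M}$ and $s=e^{\gamma/2}$. Both $\psi$ and $\gamma$ are bounded on $\Sigma$, so
$$\iint w^{-3}\big(\sqrt f-s\sqrt M\big)^2\le CK^3\Delta .$$
Equality of the masses and the Cauchy-Schwarz inequality give $|1-s^2|^2\le CK^4\Delta$. This completes (6.1).

For (6.2), use
$$(\sqrt t-1)^2\le t\ln t-t+1\le C(1+\ln_+t)(\sqrt t-1)^2,$$
the bound $\ln_+(f/M)\le CKw^2$, and Hölder's inequality. ∎

It remains to control $O$. We adapt Guo's macroscopic equations [16] to the function $\ln(f/M)$.

**Proposition 6.2.** *There is a quadratic functional $\mathcal I(\psi)$, with $|\mathcal I(\psi)|\le C\|\psi\|^2_{L^2(\Sigma)}$, with the following property. If $\varepsilon\ge0$ and $\varepsilon\partial_t\psi+\mathcal T\psi=\varepsilon R$ on $\Sigma$, then*
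$$\varepsilon\frac d{dt}\mathcal I(\psi)+O^2\le C\varrho^2,\qquad\varrho=\|\psi^\perp\|_{L^2(\Sigma)}+\varepsilon\sum_\mu\|R_\mu\|_{L^2(\mathbb T^2)} .$$
*The constants do not depend on $\varepsilon$.*

**Proof.** We have
$$\mathcal TP\psi=\bar v\cdot(\nabla\psi_0-J\bar p)+\sum_{i\le2,\,j\le3}v_iv_j\,\partial_ip_j+|v|^2\,\bar v\cdot\nabla\lambda .$$
Test the equation with $\chi_\mu$. Let $\simeq$ mean equality up to a term whose norm in $H^{-1}(\mathbb T^2)$ is at most $C\varrho$. The indices $0$, $2e_3$, $e_3$, $e_1$, $e_2$ give
$$\varepsilon\partial_t\psi_0\simeq0,\qquad\varepsilon\partial_t\lambda\simeq0,\qquad\varepsilon\partial_tp_3\simeq0,\qquad\varepsilon\partial_t\bar p+\nabla\psi_0-J\bar p\simeq0 .$$
Let $\pi$ be the vector of the $\psi^\perp_\mu$ for the indices $e_i+2e_3$, $e_i+e_3$, $2e_i$ ($i=1,2$) and $e_1+e_2$. These indices give
$$\varepsilon\partial_t\pi+\mathsf S(p,\lambda)\simeq0,\qquad\mathsf S(p,\lambda)=(\nabla\lambda,\ \nabla p_3,\ \partial_1p_1,\ \partial_2p_2,\ \partial_1p_2+\partial_2p_1).$$

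We work on the nonzero Fourier modes in $x$. There $\|\mathsf S(p,\lambda)\|_{H^{-1}}$ is equivalent to $\|(p,\lambda)\|_2$, and $O$ is equivalent to $\|(\psi_0,p,\lambda)\|_2$. Put
$$\mathcal I_1=(\pi,\mathsf S(p,\lambda))_{H^{-1}},\qquad\mathcal I_2=(\bar p,\nabla\psi_0)_{H^{-1}} .$$
Since $\|\pi\|_2\le C\varrho$, the equations above give
$$\varepsilon\mathcal I_1'\le-c\|(p,\lambda)\|_2^2+C\varrho(\varrho+O),\qquad\varepsilon\mathcal I_2'\le-c\|\psi_0\|_2^2+C\|p\|_2^2+C\varrho^2 .$$
Take for $\mathcal I$ a multiple of $C_1\mathcal I_1+\mathcal I_2$ with $C_1$ large. The computation remains valid for $\varepsilon=0$. ∎

**Proof (of Theorem 1.1).** Existence, uniqueness and positivity have been proved. A translation in $v_3$, made from the outset, lets us assume that $M$ is centered.

Fix $\theta=5/(j+3)<1/8$. Interpolating between $g\le Cw^8$ and Proposition 5.2 gives $g\le Kw^{-9}$ with $K=C_\theta(1+t)^\theta$. Thus Proposition 6.1 applies for $t\ge t_1$, with $d=0$. Proposition 6.2 with $\varepsilon=0$ gives $O^2\le CK\mathcal D(g)$. Since $m_j\le C(1+t)$, we obtain
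$$H\le C(1+t)^{7\theta}\,\mathcal D(g)^{1-\theta},\qquad H'=-\mathcal D(g).$$
Integration gives $H\le C(1+t)^{8-1/\theta}$. This use of slowly growing moments goes back to [24].

As $\theta$ is arbitrarily small, $\|g-M\|_1\le C\sqrt H$ decays faster than any power of $t$. Hence
$$m_k\le C+\|g-M\|_1^{1/2}(C+m_{2k})^{1/2}\le C_k .$$
By Propositions 5.1 and 5.3, $g$ is bounded in $\mathcal S$ for all times. Interpolation with the $L^1$ decay finishes the proof. ∎

## 7 Strong magnetic fields

We need a stability result for (1.1) that is uniform in $\varepsilon$ and allows polynomial tails. Fix $n\ge6$ and $k\ge9$. Choose $\eta_*\in(0,1]$ so that $\|f-M\|_{6,9}\le\eta_*$ implies $f\ge M/2$ on $\Sigma$. By Sobolev's embedding, this condition also implies $f+|\nabla_vf|\le Cw^{-9}$.

**Proposition 7.1.** *There is $\varepsilon_1>0$ with the following property. Let $f\ge0$ solve (1.1) on $[0,T]$ with $\varepsilon\le\varepsilon_1$, and suppose that $h=f-M$ satisfies $\|h\|_{n,k}\le\eta_*$ on $[0,T]$. Then*
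$$\|h(t)\|^2_{n,k}\le Ce^{-t}\|h(0)\|_{n,k}^2+C\int_0^te^{s-t}\|h(s)\|^2_{0,k+2n}\,ds .$$

**Proof.** We have $\partial_th+\varepsilon^{-1}\mathcal Th=N(f,h)+N(h,M)$. Lemma 2.1 gives
$$\frac d{dt}\|h\|^2_{n,k}+2\mathcal G\le C_0\|h\|_{n,k}^2,\qquad\mathcal G=\sum_{j\le n}\iint w^{2k}|\nabla_vD^jh|^2_{A[f]} .$$

We add a mixed term, as in [26]. Let
$$\varphi=D^{n-1}h,\qquad X=\nabla_x\varphi,\qquad V=\nabla_{\bar v}\varphi,\qquad\mathcal C=\iint w^{2k}X\cdot V .$$
We have $[\nabla_x,\mathcal T]=0$ and $[\nabla_{\bar v},\mathcal T]=\nabla_x-J\nabla_{\bar v}$. The commutator of $D^{n-1}$ with $\mathcal T$ acts antisymmetrically on the indices of $\varphi$, and so drops out of $\mathcal C'$. The transport term therefore contributes $\varepsilon^{-1}\iint w^{2k}(-|X|^2+X\cdot JV)$ to $\mathcal C'$.

The remaining terms are estimated by Lemma 2.1 and polarization, using the fields $\partial_{x_i}$, $\partial_{v_i}$ and $\partial_{x_i}+\partial_{v_i}$. This yields
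$$\mathcal C'\le\frac1{2\varepsilon}\big(\|V\|_{0,k}^2-\|X\|_{0,k}^2\big)+C\big(\mathcal G+\|h\|^2_{n,k}\big).$$
Put $\mathcal Y=\|h\|_{n,k}^2+\Lambda\varepsilon\,\mathcal C$, and note that
$$\|h\|^2_{n,k}\le C\big(\|X\|^2_{0,k}+\|\nabla_v\varphi\|^2_{0,k}+\|h\|^2_{n-1,k}\big).$$
Choose $\Lambda$ large, and then $\varepsilon_1$ so that $\Lambda\varepsilon_1$ is small. Then $\frac12\|h\|_{n,k}^2\le\mathcal Y\le2\|h\|^2_{n,k}$, and
$$\mathcal Y'+\mathcal G+3\|h\|^2_{n,k}\le C\big(\|\nabla_v\varphi\|^2_{0,k}+\|h\|^2_{n-1,k}\big).$$
Since $A[f]\ge cw^{-3}I$, weighted interpolation gives, for every $\eta>0$,
$$\|\nabla_v\varphi\|_{0,k}^2\le\eta\,\mathcal G+C_\eta\|h\|^2_{n-1,k+2},\qquad\|h\|^2_{n-1,k+2}\le\eta\|h\|^2_{n,k}+C_\eta\|h\|^2_{0,k+2n} .$$
Hence $\mathcal Y'+\mathcal Y\le C\|h\|_{0,k+2n}^2$. ∎

**Proposition 7.2.** *Let $j=\max\{187,4(k+2n)\}$, $R_0>0$ and $0<\eta'\le\eta_*$. There are $\eta,\varepsilon_2>0$ with the following property. Let $\varepsilon\le\varepsilon_2$, and let $f\ge0$ solve (1.1) with the mass, momentum and total energy of $M$. Suppose that*
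$$\|f(0)-M\|_{n,k}\le\eta,\qquad m_j(0)\le R_0 .$$
*Then $f$ is global and $\|f(t)-M\|_{n,k}\le\eta'(1+t)^{-2}$. Moreover, this norm decays faster than any power of $t$.*

**Proof.** Let $h=f-M$ and $\eta<\eta'$. Consider an interval $[0,T]$ on which $\|h(t)\|_{n,k}\le\eta'(1+t)^{-2}$. No constant below depends on $T$, $\varepsilon$ or $\eta$.

On this interval $\rho_2\le C$ and $\|E\|_\infty\le C(1+t)^{-2}$. Lemma 5.1 gives $m_j'\le C+C(1+t)^{-2}m_j$, so that $m_j\le C(1+t)$.

Proposition 6.1 applies with $K=C$. By the Cauchy-Schwarz inequality, $\|\rho-\bar\rho\|_2\le CU$. Hence
$$\|E\|_2^2+W\le CU^2,\qquad d=\varepsilon W\le C\varepsilon U .$$
The function $\psi=\ln(f/M)$ satisfies the equation of Proposition 6.2 with $R=N(f,f)/f$. The symmetrized weak form of $Q$ gives
$$\Big|\int Q(f,f)\,\varphi\,dv\Big|\le C\rho\,\|\nabla\varphi\|_\infty\,\mathcal D_v^{1/2} .$$
Taking $\varphi=\chi_\mu/f$, we get $\|R_\mu\|_2^2\le C(\mathcal D(f)+U^2)$. For small $\varepsilon$, (6.1) and Proposition 6.2 therefore give
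$$U^2\le C_1\big(\mathcal D(f)-C_2\,\varepsilon\,\mathcal I'\big).$$

Define
$$\mathcal H=H+\frac{\varepsilon W}{2\Theta}+C_2\,\varepsilon\,\mathcal I .$$
By Proposition 2.3, the sum of the first two terms has derivative $-\mathcal D(f)$. Also $|\mathcal I|+W\le CU^2\le CH$. For small $\varepsilon$, $\mathcal H$ is thus equivalent to $H$, and $\mathcal H'\le-U^2/C_1$.

By (6.2) and $u^2\le|h|$, we have $\mathcal H(0)\le C\eta$. Also by (6.2), $\mathcal H\le CU^{2-2\theta}(1+t)^\theta$ with $\theta=5/(j+3)\le1/38$. Integration gives
$$\mathcal H(t)\le C\min\big\{\eta,\ (1+t)^{2-1/\theta}\big\}\le C\eta^{1/2}(1+t)^{-18} .$$
It follows that
$$\|h\|^2_{0,k+2n}\le\|h\|_\infty\|h\|_1^{1/2}\|w^jh\|_1^{1/2}\le C\mathcal H^{1/4}(1+t)^{1/2}\le C\eta^{1/8}(1+t)^{-4} .$$
Proposition 7.1 now gives $\|h(t)\|_{n,k}\le C\eta^{1/16}(1+t)^{-2}$. For small $\eta$ this strictly improves the assumed bound. By continuity and Proposition 2.1, $f$ is global and the bound holds for all times.

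The inequality $\mathcal H'\le-U^2/C_1$ does not involve $j$, and all moments of $f(0)$ are finite. Repeating the last steps with larger $j$ gives every polynomial rate. ∎

**Proof (of Theorem 1.2).** As before, we assume that $g^{\rm in}$ has zero momentum. Since $\mathcal S$ is metrizable, it suffices to consider sequences $\varepsilon\to0$ and $f^{\rm in}\to g^{\rm in}$, and to prove that the conclusions hold eventually.

Let $V(t)$ solve $\varepsilon\bar V'=J\bar V$, $V_3'=0$, with $V(0)$ the mean velocity of $f^{\rm in}$. The change of unknown
$$f\mapsto f\big(t,\ x-J\bar V(t),\ v+V(t)\big)$$
preserves (1.1), and the new unknown has zero momentum. Since $|V(t)|=|V(0)|\to0$, we may assume $V=0$. Then $M^\varepsilon$ is centered, independent of time, and tends to $M$.

Fix $n\ge6$, $k\ge9$ and $\eta'\le\eta_*$. Let $R_0=1+\sup_tm_j(g(t))$, which is finite by Theorem 1.1, and take $\eta\le\eta'$ from Proposition 7.2. By Theorem 1.1 there is $T$ such that
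$$\|g(t)-M\|_{n,k}\le\eta/2\qquad\text{for }t\ge T .$$
By Proposition 2.2, $f^\varepsilon$ eventually exists on $[0,T]$ and converges to $g$ there. Hence $f^\varepsilon(T)$ eventually satisfies the hypotheses of Proposition 7.2, with the Maxwellian $M^\varepsilon$. For $(n,k)=(6,9)$ this proves assertions 1 and 2.

For general $n,k$ it gives
$$\limsup\ \sup_{t\ge0}\|f^\varepsilon(t)-g(t)\|_{n,k}\le2\eta' .$$
Since $\eta'$ is arbitrarily small, assertion 3 follows. ∎

## Appendix A. Proofs of Lemma 2.1 and Propositions 2.1, 2.2

**Proof (of Lemma 2.1).** Leibniz's rule applies to $N$ for constant vector fields, because $N$ commutes with translations in $x$ and $v$. The kernels are bounded, so
$$\sup_v\big(|A[f]|+|b[f]|+|\Gamma[f]|\big)\le C\|w^2f(x,\cdot)\|_{L^2_v} .$$
We also have $\|E[f]\|_2\le C\|f\|_{0,2}$. The embedding $H^2(\mathbb T^2)\subset L^\infty$ then gives
$$\|N(f,h)\|_{0,k}\le C\min\big\{\|f\|_{2,2}\|h\|_{2,k},\ \|f\|_{0,2}\|h\|_{4,k}\big\}.\tag{A.1}$$
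This implies the last assertion of the lemma.

For the first assertion, consider a term of $\partial N(f,h)$ in which $i$ derivatives fall on $f$.

- If $2\le i\le4$, use the first bound in (A.1). If $i\ge5$, use the second.
- If $i=0$, integration by parts gives $-\iint w^{2k}|\nabla_v\partial h|^2_A$, plus terms bounded by $C\|f\|_{2,2}\|h\|^2_{n,k}$.
- If $i=1$, write $\partial=Z\partial'$ with $Z$ a single field, and put $\varphi=\partial'h$ and $A'=A[Zf]$. The only term with too many derivatives is $\iint w^{2k}(A':\nabla_v^2\varphi)\,Z\varphi$. Up to terms with at most one derivative on each factor $\varphi$, it equals
$$-\iint w^{2k}A'\nabla_v\varphi\cdot Z\nabla_v\varphi=\frac12\iint Z(w^{2k}A')\,\nabla_v\varphi\cdot\nabla_v\varphi .$$
All these terms are bounded by $C\|f\|_{4,2}\|h\|_{n,k}^2$. ∎

**Proof (of Proposition 2.1).** Starting from the constant-in-time function $f_0=f^{\rm in}$, we solve successively
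$$\partial_tf_{j+1}+\varepsilon^{-1}\mathcal Tf_{j+1}=N(f_j,f_{j+1}),\qquad\text{respectively}\qquad\partial_tf_{j+1}=\mathcal L_{f_j}f_{j+1},$$
with the given datum. In the first case we compose with $\Phi_{t/\varepsilon}$. Both problems are then linear degenerate parabolic equations, whose coefficients are bounded with all their derivatives in $(y,v)$.

We solve them by adding a viscosity in $(y,v)$ and letting it vanish. Lemma 2.1 provides the bounds in $\mathcal S$, and the maximum principle preserves nonnegativity. The second problem preserves gyrotropy, since $\mathcal L_{f_j}$ commutes with the flow. In both cases
$$\frac d{dt}\|f_{j+1}\|_{n,k}\le C\big(\|f_j\|_{6,2}\|f_{j+1}\|_{n,k}+\|f_j\|_{n,2}\|f_{j+1}\|_{n-1,k}\big).$$
For $(n,k)=(6,2)$, this bounds the iterates on an interval depending only on $\|f^{\rm in}\|_{6,2}$. Induction on $n$ bounds all their norms on the same interval. The same induction, applied to a solution, proves the continuation criterion.

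By (A.1) and the case $i=0$ above, the differences $\delta_j=f_{j+1}-f_j$ satisfy
$$\frac d{dt}\|\delta_j\|_{0,2}\le C\big(\|\delta_j\|_{0,2}+\|\delta_{j-1}\|_{0,2}\big).$$
This gives convergence of the iterates, and the same estimate gives uniqueness. ∎

**Proof (of Proposition 2.2).** We use the usual corrector of averaging theory [23],
$$g_1=\frac1{2\pi}\int_0^{2\pi}\alpha\,\big(N(g,g)-\langle N(g,g)\rangle\big)\circ\Phi_\alpha\,d\alpha .$$
It belongs to $C^1([0,T];\mathcal S)$ and satisfies $\mathcal Tg_1=N(g,g)-\langle N(g,g)\rangle$. Hence $G=g+\varepsilon g_1$ solves (1.1) up to an error $O(\varepsilon)$ in $\mathcal S$. The difference $h=f^\varepsilon-G$ satisfies
$$\partial_th+\varepsilon^{-1}\mathcal Th=N(f^\varepsilon,h)+N(h,G)+O(\varepsilon).$$
Since $A[f^\varepsilon]\ge0$, Lemma 2.1 gives, for $n\ge6$ and $k\ge2$,
$$\frac d{dt}\|h\|_{n,k}\le C\big(1+\|h\|_{n,k}\big)\|h\|_{n,k}+C\varepsilon .$$
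Gronwall's lemma and Proposition 2.1 conclude the proof. ∎

## Appendix B. Proof of Proposition 5.3

The coefficients of $\mathcal L_g$ are bounded. By (2.3) and Proposition 3.1, its principal part is bounded below by $cw^{-3}I$. The Krylov-Safonov theorem [20] gives interior Hölder estimates for bounded solutions of uniformly parabolic equations in nondivergence form with bounded coefficients. Fix $t_2\in(t_1,T^*)$. It follows that the functions $g(t)$, $t_2\le t<T^*$, are equicontinuous on compact sets.

Let $g_\lambda$ be the mollification of $g$ in phase space at scale $\lambda$. Since $g$ decays rapidly, uniformly in $t$,
$$\sup_{t\ge t_2}\|w^l(g-g_\lambda)\|_\infty\to0\quad\text{as }\lambda\to0,\ \text{for every }l.\tag{B.1}$$
For fixed $\lambda$, $g_\lambda$ is bounded in $\mathcal S$.

Fix $n\ge1$, and put $X=\|w^{-3/2}D^{n+1}g\|_2$ and $p_j=2(n+1)/j$. On a unit cube, the Gagliardo-Nirenberg inequality reads
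$$\|D^ju\|_{p_j}^{p_j}\le C\|u\|_\infty^{p_j-2}\big(\|D^{n+1}u\|_2^2+\|u\|_\infty^2\big),\qquad1\le j\le n .$$
Apply it to $u=g-g_\lambda$, multiply by the weights, and sum over the cubes. Since $p_j>2$, (B.1) absorbs any power of $w$ with a small constant. For every $\eta>0$ we obtain
$$\|w^{10}D^jg\|_{p_j}\le(\eta X+C_\eta)^{j/(n+1)},\qquad1\le j\le n.\tag{B.2}$$
For $j=0$, where $p_0=\infty$, the left side is bounded by assumption.

We now estimate $D^ng$. The function $g$ is even in $\bar v$ at fixed $y$. For each component of $D^ng$, the derivatives $D_{\bar v}$ and $D_y$ therefore have opposite parities in $\bar v$, and so
$$\iint w^{-3}|\nabla_vD^ng|^2=X^2 .$$
Use the divergence form $N(g,g)=\operatorname{div}_v(A\nabla_vg-bg-Eg)$, and put $R_i(x)=\int|D^ig|\,dv+|\nabla^iE|$. We find
$$\frac d{dt}\|D^ng\|_2^2+cX^2\le CX\sum_{\substack{0\le i,j\le n\\ i+j\le n+1}}\|w^{3/2}R_i\,D^jg\|_2 .$$
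We have $\|R_i\|_{L^{p_i}(\mathbb T^2)}\le C\|w^4D^ig\|_{p_i}$ and $1/p_i+1/p_j\le1/2$. By Hölder's inequality and (B.2), each term of the sum is at most $C(\eta X+C_\eta)$. The same bound holds for $\|D^ng\|_2$.

Choosing $\eta$ small gives
$$\frac d{dt}\|D^ng\|_2^2+\|D^ng\|_2^2\le C\qquad\text{on }[t_2,T^*).$$
Thus all Sobolev norms of $g$ are bounded. Interpolation with the weighted $L^\infty$ bounds shows that $g$ is bounded in $\mathcal S$. ∎

## References

[1] N. D. Alikakos, $L^p$ bounds of solutions of reaction-diffusion equations, Comm. Partial Differential Equations 4 (1979).

[2] A. Babin, A. Mahalov, B. Nicolaenko, Global regularity of 3D rotating Navier-Stokes equations for resonant domains, Indiana Univ. Math. J. 48 (1999).

[3] D. Bakry, I. Gentil, M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.

[4] J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol, J. Yang, Finite time singularities in the Landau equation with very hard potentials, arXiv:2602.05981.

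[5] M. Bostan, The Vlasov-Poisson system with strong external magnetic field. Finite Larmor radius regime, Asymptot. Anal. 61 (2009).

[6] M. Bostan, High magnetic field equilibria for the Fokker-Planck-Landau equation, Ann. Inst. H. Poincaré Anal. Non Linéaire 33 (2016).

[7] M. Bostan, C. Caldini, Finite Larmor radius approximation for the Fokker-Planck-Landau equation, arXiv:1207.0940. See also M. Bostan, C. Caldini-Queiros, Quart. Appl. Math. 72 (2014), 513–548.

[8] M. Bostan, A. Finot, The finite Larmor radius regime: collisional setting and fluid models, Commun. Contemp. Math., doi:10.1142/S0219199719500470.

[9] J. W. Burby, A. J. Brizard, H. Qin, Energetically-consistent collisional gyrokinetics, arXiv:1503.07185.

[10] S. Chandrasekhar, Dynamical friction I, Astrophys. J. 97 (1943).

[11] L. Desvillettes, Entropy dissipation estimates for the Landau equation in the Coulomb case and applications, J. Funct. Anal. 269 (2015).

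[12] E. Frénod, E. Sonnendrücker, The finite Larmor radius approximation, SIAM J. Math. Anal. 32 (2001).

[13] W. Golding, C. Henderson, Global smooth solutions to the inhomogeneous Landau-Fermi-Dirac equation, arXiv:2608.31071.

[14] M. P. Gualdani, N. Guillen, N. Pavlović, M. Tasković, N. Zamponi, The fuzzy Landau equation: global well-posedness and Fisher information, arXiv:2507.08689.

[15] N. Guillen, L. Silvestre, The Landau equation does not blow up, Acta Math. 234 (2025).

[16] Y. Guo, The Landau equation in a periodic box, Comm. Math. Phys. 231 (2002).

[17] Y. Guo, The Vlasov-Poisson-Landau system in a periodic box, J. Amer. Math. Soc. 25 (2012).

[18] M. Hauray, A. Nouri, Well-posedness of a diffusive gyrokinetic model, arXiv:1005.2104.

[19] C. Henderson, S. Snelson, A. Tarfulea, Local existence, lower mass bounds, and a new continuation criterion for the Landau equation, J. Differential Equations 266 (2019).

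[20] N. V. Krylov, M. V. Safonov, A certain property of solutions of parabolic equations with measurable coefficients, Math. USSR Izv. 16 (1981).

[21] J. Luk, Stability of vacuum for the Landau equation with moderately soft potentials, arXiv:1807.07551.

[22] J. Moser, A Harnack inequality for parabolic differential equations, Comm. Pure Appl. Math. 17 (1964).

[23] S. Schochet, Fast singular limits of hyperbolic PDEs, J. Differential Equations 114 (1994).

[24] G. Toscani, C. Villani, On the trend to equilibrium for some dissipative systems with slowly increasing a priori bounds, J. Stat. Phys. 98 (2000).

[25] C. Villani, On the Cauchy problem for Landau equation: sequential stability, global existence, Adv. Differential Equations 1 (1996).

[26] C. Villani, Hypocoercivity, Mem. Amer. Math. Soc. 202 (2009).
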